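# Anomalous dissipation from rest for the Navier–Stokes equations with smooth forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zeroth law of turbulence asserts that a fluid driven at large scales dissipates energy at a rate which does not vanish with the viscosity. We construct smooth, uniformly bounded solutions of the three-dimensional Navier–Stokes equations on the torus which start from rest, are driven by forces converging in $C^\infty$ of space and time, and dissipate a fixed amount of energy in unit time along a sequence of vanishing viscosities. In earlier examples with smooth data, the uniform bounds on the forces stay below the Lipschitz threshold. Our proof builds an inviscid cascade of shear layers, in which a small vibration of the fluid removes inertia and reduces the dynamics to the porous media equation. The cascade ends in a fast local instability, which carries a fixed fraction of the energy to the viscous scale.

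## 1. Introduction

We consider the incompressible Navier–Stokes equations on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$,
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+f,\qquad \operatorname{div}u=0. \tag{1.1}$$
Kolmogorov's theory postulates that the dissipation $\nu\int_0^T\|\nabla u\|_{L^2}^2\,dt$ can stay bounded away from zero as $\nu\to0$, although neither the datum nor the force contains small scales. The small scales must then be produced by the nonlinearity.

The analogous prediction for passive scalars is by now well understood. After the first example of Drivas, Elgindi, Iyer and Jeong [DEIJ], Colombo, Crippa and Sorella [CCS] obtained anomalous dissipation under uniform bounds up to the Obukhov–Corrsin threshold, using alternating shear flows at well separated scales. Dissipation which is continuous in time was obtained in [AV, BSW]. In these works the velocity field is prescribed, and [CCS] singles out the corresponding problem for (1.1) as a major challenge.

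Bruè and De Lellis [BD] turned a scalar example into a solution of (1.1) by taking the scalar as the third component of the velocity. Their forces are bounded in $C_tC^\alpha_x$ for all $\alpha<1$. This approach has since produced Onsager-critical bounds, time-independent forces and various dissipation profiles [BCCDS, JS, Ch, CP]. In all these examples the force drives the small eddies directly, and its uniform regularity is below Lipschitz. As explained in [BD], an example with smooth data and uniformly smooth forces requires a finite-time singularity for the smoothly forced Euler equations.

Such singularities were recently constructed, in the wake of the work of Córdoba and Martínez-Zoroa [CM]; see [AB, O1, ABC]. They are made of waves whose gradients diverge while their energies tend to zero, so they do not by themselves yield dissipation. We prove the following.

**Theorem A** (Anomalous dissipation with smooth forces). *There exist viscosities $\nu_n\to0$ and forces $f_n,f\in C^\infty([0,1]\times\mathbb T^3)$ with*
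$$f_n\to f\quad\text{in }C^\infty([0,1]\times\mathbb T^3),$$
*such that the solutions $u_n$ of (1.1) with $u_n(0,\cdot)=0$ are smooth on $[0,1]\times\mathbb T^3$, satisfy $\sup_n\|u_n\|_{L^\infty}<\infty$, and*
$$\liminf_{n\to\infty}\ \nu_n\int_0^1\!\!\int_{\mathbb T^3}|\nabla u_n|^2\,dx\,dt>0 .$$

This is the zeroth law in the formulation of [BD], with all space and time derivatives of the forces under control. As in [BD], the forces depend on $n$, and the dissipation concentrates at the final time. We do not obtain a single force for all viscosities, nor uniform Hölder bounds on $u_n$.

The geometry of our cascade, made of alternating layers at superexponentially separated scales, comes from [CCS]. The idea of letting each layer amplify a tiny seed of the next one comes from [CM, AB]. The new difficulty is that the layers now have amplitude of order one. Each must pass almost all of its energy to the next, and the motion which does this must then be stopped.

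We stop it by vibrational control (see [Bu] for the general method), using a cancellation which turns the Boussinesq equations into the porous media equation. The transfer itself is described by the dispersionless Toda system. Its sorting property is classical [BB], and a relation with porous media was noted in [KM]. The last stage uses large-amplitude geometric optics [Se] and short-wave centrifugal instabilities [HL, LH]. Pulses which grow on a shear and then decay by viscosity are also used to generate a Reynolds stress in [O2]. None of these results is needed in the proofs.

**Plan of the paper.** Section 2 describes the strategy and Section 3 sets up an asymptotic calculus. In Section 4 we construct the profile of the cascade. In Section 5 we fix the parameters, state two propositions and deduce Theorem A. The propositions are proved in Sections 6 and 7.

## 2. Strategy of the proof and heuristics

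This section is a guide and is not used in the proofs. Write $u=(v,\theta)$, where $v$ is horizontal and $\theta=u_3$. At the beginning of a stage, $v$ is almost at rest and $\theta\approx\Phi(\lambda y)$ on a set of large measure. At the end, $\theta\approx\Phi(\lambda Mx)$ on a slightly smaller set.

### 2.1. Gravity from a smooth force

Tilting the direction of the flow by a small angle produces a Coriolis force. With a suitable normalization $G(t)\in\mathbb R^2$ of the angle, one finds the Boussinesq system
$$\partial_tv+v\cdot\nabla v+\nabla p=\theta\,G'(t),\qquad \partial_t\theta+v\cdot\nabla\theta=0 .$$
To overturn a layer of thickness $1/\lambda$ in time $\tau$, one needs $|G|\sim1/(\lambda\tau)$. If $\tau=\lambda^{-o(1)}$, the tilt is produced by a force which is small in every $C^N$. The Rayleigh–Taylor instability then grows fingers of frequency $\lambda M$ from negligible seeds.

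### 2.2. Removing inertia

Write $v=P(\theta G)+m$, where $P$ is the Leray projection. The only source in the equation for $m$ is
$$P\big[\theta\,\nabla\big(G_iG_j\,\partial_i\partial_j\Delta^{-1}\theta\big)\big].$$
We let $G$ oscillate rapidly, with average $g\,e_2$, and with $G\otimes G$ of average $g^2\,\mathrm{Id}$. The averaged source is $g^2P(\theta\nabla\theta)=0$. Hence the averaged velocity is $g\,P(\theta e_2)$, and it stops when $g$ does.

### 2.3. The profile

For slender fingers, the porous media equation preserves the form $\theta=\mathsf b(t,y)+\mathsf a(t,y)\cos s$. It can bring a half period of a cosine in $y$ close to $\cos s$. Only the increasing part of a profile is unstable, so we rearrange the cosine in such a way that this part fills almost the whole period.

### 2.4. Dissipation

The tilt must be localized in $x_3$. A slow viscous decay of the layers would therefore be nonuniform in $x_3$, and would bend the streamlines too much. We take the viscosity so small that the cascade does not see it, and destroy part of the last layer quickly. A long Kelvin–Helmholtz wave curves the layer. The curvature amplifies a long train of weak pulses at the viscous scale, each of which removes a little energy.

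## 3. Notations and preliminaries

Integrals and measures on tori of dimension two and three are normalized. The letters $C,c$ denote absolute positive constants, and $C_k$ depends only on $k$. The projection $P$ preserves constant fields. We set $\nabla^\perp=(-\partial_y,\partial_x)$ and $((\nabla v)^Tw)_i=\partial_iv\cdot w$.

### 3.1. Asymptotic classes

In Sections 6 and 7, all objects depend on an index along which a parameter $M$ tends to infinity. We write $A\lesssim B$ if $A\le M^{o(1)}B$.

Each variable is assigned a *frequency*, lying between two fixed powers of $M$. The *normalized* variable is its product with this frequency. We write $F=O(B)$ if $F$ and each fixed derivative of $F$ in the normalized variables are $\lesssim B$ in the supremum norm. All our functions are $O(M^n)$ for some $n$.

A function is *negligible* if it is $O(M^{-n})$ for all $n$. Identities, support conditions and vanishing conditions are understood modulo negligible functions, unless they are called exact. An operator has *norm* $B$ if it maps $O(B')$ to $O(BB')$.

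We use three elementary facts.

* Bounds multiply under products. A sum of a fixed number of terms obeys the largest of their bounds.
* If $F_j=O(M^{-n_j})$ with $n_j\to\infty$, then $\sum F_j$ is well defined, by truncation at an index which grows slowly enough. Consequently, Neumann series and the contraction principle are available whenever the relevant norm is $M^{-c}$. Derivatives are bounded operators, so there is no loss of derivatives.
* By interpolation, $\sup|F|\lesssim B$ implies $F=O(B)$. This also holds on a subset, if the bound is known on a neighborhood of unit size in the normalized variables.

A second parameter $R\le M^{1/C_0}$ will be present. We write
$$\mathcal R=R^C,\qquad h=R^C/M,\qquad L=(\log M)^2,$$
where the exponent $C$ may increase from one line to the next. The constant $C_0$ is chosen last, so $\mathcal R$ is as small a power of $M$ as needed.

### 3.2. Profiles

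Given a phase $\phi$, a *profile* $F(t,x,s)$, with $s\in\mathbb T$, stands for the function $F(t,x,\phi(t,x))$. Its mean in $s$ is $\bar F$, and its *fast part* is $\tilde F=F-\bar F$. The total gradient is $\nabla=\nabla'+\nabla\phi\,\partial_s$, where $\nabla'$ acts at fixed $s$.

We will always have $|\nabla\phi|$ larger than the norm of $\nabla'$ by a fixed power of $M$. Then $\Delta$ is inverted on fast profiles by a Neumann series around $|\nabla\phi|^2\partial_s^2$. This defines $P$ on fast profiles. It is a local operator, whose leading part is the orthogonal projection onto $(\nabla\phi)^\perp$. Since $\tilde F$ is a Laplacian, the functions represented by $F$ and $\bar F$ have the same integral.

If $\xi$ is fast and divergence-free, then $\partial_s(\xi\cdot\nabla\phi)=-\operatorname{div}'\xi$, and so
$$\xi\cdot\nabla=\xi\cdot\nabla'-(\partial_s^{-1}\operatorname{div}'\xi)\,\partial_s. \tag{3.1}$$
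The construction can be iterated, with a phase that is itself a profile.

### 3.3. Multipliers and flows

**Lemma 3.1.** *Consider a torus whose size is at most a power of $M$.*

(i) *Fourier multipliers with $|\partial^k\mathfrak m(\xi)|\le C_k|\xi|^{-k}$ have norm $1$. This remains true if the time derivative in the definition of the classes is $\partial_t+v\cdot\nabla$, where $v$ is divergence-free and $\nabla v=O(M^{-c})$.*

(ii) *Suppose that the gradient of a vector field in the normalized space variables, multiplied by the length of the time interval, is $O(M^{-c})$. Then its flow has normalized gradient $\mathrm{Id}+O(M^{-c})$. If the normalized derivatives of the flow in time and in the parameters are $O(1)$, then composition with the flow or its inverse preserves the classes.*

*Proof.* For (i), decompose dyadically. Frequencies above a large power of $M$ contribute a negligible amount. There remain at most a constant times $\log M$ convolutions, with kernels $K_j$ bounded in $L^1$. In the Lagrangian coordinates of $v$ the kernel is $K_j(X_t(\alpha)-X_t(\alpha'))$. Its time derivatives obey the same bounds, because those of $X_t(\alpha)-X_t(\alpha')$ are $\lesssim|\alpha-\alpha'|$. Part (ii) follows by differentiating the ordinary differential equation and using the chain rule. ∎

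## 4. Construction and main properties of the profile

We write $\{F,H\}=F_sH_y-F_yH_s$, and $K_k$ for any bound of the form $\exp(C_k\delta^{-C_k})$.

**Lemma 4.1.** *For every small $\delta>0$ there are a smooth function $\Phi_\delta:\mathbb T\to\mathbb R$ and closed intervals $J^0_\delta\subset J^1_\delta\subset J_\delta\subset(0,2\pi)$ with the following properties. Each interval is at distance at least $\delta^C$ from the complement of the next, and $|J_\delta^0|\ge2\pi-C\delta$.*

(i) *$\Phi_\delta$ has the same distribution as the cosine, and $\|\Phi_\delta\|_{C^k}\le K_k$. Moreover $\Phi_\delta(J_\delta)\supset[-\frac12,\frac12]$, and $|\Phi_\delta'-\frac12\sqrt{1-\Phi_\delta^2}|\le C\delta$ on $J_\delta\cap\{|\Phi_\delta|\le\frac12\}$.*

(ii) *For $\delta'\in[\delta/2,\delta]$ there is a smooth solution $\Theta(\mathsf t,s,y)$ on $[0,\infty)\times\mathbb T\times\mathbb R$ of*
$$\partial_{\mathsf t}\Theta+\{\Psi,\Theta\}=0,\qquad \Psi=\partial_s^{-1}\tilde\Theta, \tag{4.1}$$
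*with $\Psi=0$ for $y\notin J_\delta^1$. On $J_\delta$, the difference $\Theta-\Phi_\delta(y)$ vanishes outside $J^1_\delta$, and its derivatives of order $k\geq0$ are bounded by $K_ke^{-\delta^C\mathsf t}$. Moreover*
$$\Theta(0,s,y)=\mathsf b_0(y)+\mathsf a_0(y)\Phi_{\delta'}(s),\qquad \partial_y\Theta(0,\cdot)\ge\delta^C,$$
*and $|\mathsf b_0|+|\mathsf a_0-1|\le C\delta$ on $J_\delta^0$.*

(iii) *The flow of $\{\Psi,\cdot\}$ between any two times has derivatives bounded by $K_k$. On functions with zero mean in $s$ and support in $J_\delta$, consider*
$$\partial_{\mathsf t}\eta+\{\Psi,\eta\}^\sim\pm\bar\Theta_y\,\eta=0, \tag{4.2}$$
*solved forward for the sign $+$ and backward for the sign $-$. The evolution operator over a time $\Delta\mathsf t$ maps $H^{k+1}$ to $H^k$ with norm at most $K_ke^{-\delta^C|\Delta\mathsf t|}$.*

*Proof.* **Step 1: The data.** On $[\delta,1-\delta]$ set
$$r_+=1-\frac{\delta^3}{\sin^2(\pi y/2)},\qquad r_-=-1+\frac{\delta^3}{\cos^2(\pi y/2)}.$$
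Then $\delta^3\le1\mp r_\pm\le\delta$ and $\delta^4\le r_\pm'\le\pi$.

Attach on each side four consecutive intervals of length $\delta^{10}$. On the first, raise both slopes to $1/\delta$. On the second, bring $r_+-r_-$ monotonically to zero, keeping the slope of $r_+$ (on the right) or of $r_-$ (on the left) equal to $1/\delta$. From there on, continue $r_+=r_-$ affinely to $\mathbb R$. Let $J^0,J^1,J,J^+$ be the interval $[\delta,1-\delta]$ with zero, two, three and four intervals attached on each side.

Put $\mathsf b=(r_++r_-)/2$ and $\mathsf a=(r_+-r_-)/2$. The distribution of $\mathsf b+\mathsf a\cos\alpha$ under $\frac{d\alpha}{2\pi}dy$ on $\mathbb T\times J^+$ has density
$$\varrho(\theta)=\int_{J^+}\frac{\mathbf 1_{r_-<\theta<r_+}\,dy}{\pi\sqrt{(r_+-\theta)(\theta-r_-)}} .$$
We compare it with $\varrho_0=1/(\pi\sqrt{1-\theta^2})$. Substituting $\cos(\pi y/2)$ as the variable gives
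$$\int_0^1\Big(d-\frac{\delta^3}{\sin^2(\pi y/2)}\Big)_+^{-1/2}dy=d^{-1/2}\qquad\text{for }d>\delta^3,$$
where the integrand is zero when the bracket is negative. Taking $d=1-|\theta|$, we see that $J^0$ contributes at most $(1-\delta)^{-1/2}\varrho_0$.

The first attached intervals contribute at most $C(\delta^{10}/\delta^4)^{1/2}$. An interval on which both slopes are at least $1/\delta$ contributes at most $\delta$. Thus $\varrho\le(1+C\delta)\varrho_0$. Clearly also $\varrho\ge(1-C\delta)\varrho_0$ for $|\theta|\le\frac12$. We now dilate $y$ by $2\pi(1-C\delta)$, so that
$$\varrho\le2\pi(1-\delta)\varrho_0. \tag{4.3}$$

**Step 2: The Toda system.** With these data we solve
$$\mathsf b_{\mathsf t}+\mathsf a\mathsf a_y=0,\qquad \mathsf a_{\mathsf t}+\mathsf a\mathsf b_y=0 .$$
Equivalently, $D_\pm r_\pm=0$, where $D_\pm=\partial_{\mathsf t}\pm\mathsf a\partial_y$. This system says that $\mathsf b+\mathsf a\cos\alpha$ is transported by $\mathcal D=\partial_{\mathsf t}+\{\mathsf a\sin\alpha,\cdot\}$, the bracket being taken in $(\alpha,y)$.

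The slopes $p_\pm=\partial_yr_\pm$ satisfy $D_\pm p_\pm=\frac12p_\pm(p_\mp-p_\pm)$. By the maximum principle they stay in $[\delta^C,\delta^{-C}]$. The solution is therefore global and smooth. The set $\{\mathsf a>0\}$ does not change, and $\mathsf a\le\mathsf a_0e^{-\delta^C\mathsf t}$.

In $\{\mathsf a>0\}$ the functions $(\mathsf b,\mathsf a)$ are local coordinates, with Jacobian $\mathsf ap_+p_-$. In these coordinates $p_\mp^{-1}D_\pm=\mathsf a(\pm\partial_{\mathsf b}-\partial_{\mathsf a})$. Hence $\partial_{\mathsf b}$ commutes with the linear system
$$p_\mp^{-1}D_\pm W_\pm=\tfrac12(W_\mp-W_\pm).$$
This system is solved by $1/p_\pm$, and therefore also by
$$W_\pm=\partial_{\mathsf b}\frac1{p_\pm}=-\frac{\partial_yp_\pm}{p_\pm^3}\pm\frac{\mathsf a_y^2}{\mathsf a\,p_+p_-p_\pm}.$$
Since $\mathsf a\ge0$, we have $\mathsf a_y^2\le2\mathsf a\|\mathsf a_{yy}\|_\infty$. So $W_\pm$ is bounded locally in time, and the maximum principle gives $|W_\pm|\le\delta^{-C}$. It follows that
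$$\partial_{\mathsf t}\frac{\mathsf a_y}{\mathsf a}=-\mathsf b_{yy}=-\frac{2\mathsf a_y^2\mathsf b_y}{p_+p_-}\,\frac{\mathsf a_y}{\mathsf a}+E,\qquad |E|\le\delta^{-C}.$$
Thus $|\mathsf a_y/\mathsf a|$ grows at most by $\delta^{-C}\mathsf t$. We conclude that $|\mathsf a_y|\le\delta^{-C}e^{-\delta^C\mathsf t}$ and $|\partial_yp_\pm|\le\delta^{-C}$.

For higher derivatives we use
$$D_\pm\partial_y^kr_\pm=\tfrac12p_\pm(\partial_y^kr_\mp-\partial_y^kr_\pm)\mp k\,\mathsf a_y\partial_y^kr_\pm+\text{lower order terms}.$$
By induction they are bounded by $K_k(1+\mathsf t)^{C_k}$. By interpolation, all derivatives of $\mathsf a$, and then of $\mathsf b_{\mathsf t}$, are bounded by $K_ke^{-\delta^C\mathsf t}$. Combining this with the uniform bound on second derivatives gives
$$\int_0^\infty\|\mathsf a\|_{C^2}\,d\mathsf t\le\delta^{-C}. \tag{4.4}$$
The limit $\mathsf b_\infty$ has distribution $\varrho$ on $J^+$, so $\mathsf b_\infty'=1/\varrho(\mathsf b_\infty)$.

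**Step 3: Rearrangement.** Consider the arc of those $\alpha\in(-\pi,0)$ with $\cos\alpha\in\mathsf b_\infty(J^+)$. On it set $n_\delta=\varrho(\cos\alpha)|\sin\alpha|$. By (4.3), $\delta^C\le n_\delta\le2-2\delta$. Cut off $n_\delta-1$ in the part corresponding to $J^+\setminus J$, and extend to $\mathbb T$ by $n_\delta(\alpha)+n_\delta(-\alpha)=2$.

A suitable primitive $S_\delta$ of $n_\delta$ is a diffeomorphism of $\mathbb T$ such that $\Phi_\delta=\cos\circ S_\delta^{-1}$ equals $\mathsf b_\infty$ on $J$. This proves (i).

Let $\mathcal Dn=0$ with $n(0)=n_{\delta'}$. Since $\mathcal D$ commutes with $\alpha\mapsto-\alpha$, the even part of $n$ remains $1$. Introduce $s=S(\mathsf t,\alpha,y)$ with $S_\alpha=n$ and $S(0)=S_{\delta'}$, and put $\Theta=\mathsf b+\mathsf a\cos\alpha$. Then $\bar\Theta=\mathsf b$.

The flow of $\mathcal D$ preserves $ds\,dy=n\,d\alpha\,dy$ and has $\dot y=\tilde\Theta$. Hence $\dot s+\Psi_y$ is independent of $s$. We choose the additive constant in $S$ so that it vanishes. This gives (4.1). The bounds in (ii), and those on the flow, follow from Step 2 and (4.4).

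**Step 4: The linear equations.** Equation (4.2) reads $\mathcal D\eta\pm\mathsf b_y\eta=\varpi(\mathsf t,y)$. Let $\eta'$ be the even part of $n\eta$. It solves the same equation and has zero mean in $\alpha$. Therefore $\varpi$ drops out of all energy estimates for $\eta'$.

In these estimates the top order commutator is bounded by $C_k\|\mathsf a\|_{C^2}$, and $\mathsf b_y\ge\delta^C$ provides damping. By (4.4) and induction on $k$, the claimed decay holds for $\eta'$ in $H^{k+1}$. It then holds in $H^k$ for $\varpi$, which is the $\alpha$-mean of $\{\mathsf a\sin\alpha,\eta'\}$. Integration along the flow gives it for $\eta$. ∎

## 5. Choice of the parameters and proof of Theorem A

### 5.1. Admissible solutions

A stage has parameters $(\lambda,M,R,\delta)$, with $\lambda\in\mathbb N$. We set
$$\varepsilon=M^{-C_1},\qquad\tau=\varepsilon^2,\qquad\iota=1/(\lambda\tau).$$
Here $10\le C_1\ll C_0$ are large absolute constants. Below, $c_0$ and $\delta_0$ are small absolute constants.

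In *stage units*, $(x,y)=\lambda(x_1,x_2)$ and $z=x_3$, possibly after exchanging the two horizontal axes. The interval $[1-\tau,1]$ is rescaled to $[0,1]$, the velocity is $(\iota v,\theta)$, and the pressure is $\iota^2p$.

**Definition 5.1.** Let $u$ be a smooth solution of the Euler equations on $[0,1]\times\mathbb T^3$ with force $f$, both vanishing near $t=0$. It is *admissible* if there is an interval $I$ such that, on $[1-\tau,1]\times\mathbb T^2\times I$, the force vanishes and the velocity and pressure do not depend on $z$, and if the following holds. Let $(v_*,\theta_*)$ be the final value there, in stage units. There are functions $b,A,\mu$ of $(x,y)$ such that:

* (A1) $v_*,\theta_*,b,A,\mu$ have Fourier support in $\{|k_1|\le R^3/M,\ |k_2|\le R\}$.
* (A2) $|\mu|\le2$ and $|\nabla b|,|\nabla A|,|\nabla\mu|\le R^3/M$. Also $|\nabla v_*|\le\varepsilon$ and $|\partial_xv_{*1}|\le\varepsilon/M$.
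* (A3) $|\theta_*-b-A\Phi_\delta(y)|\le1/M$ wherever $\mu\ge\frac18$ and $y\in J_\delta+2\pi\mathbb Z$.
* (A4) $\sup|(u_1,u_2)|\le1$, $\ \max(\sup|u_3|,\frac32)\le2$, $\ \sup(|b|+|A-1|)\le c_0$, $\ |I|\ge1$ and $|\{\mu\ge\frac78\}|\ge\frac12$.

Given $N\ge1$ and $\rho>0$, we impose on two consecutive sets of parameters the conditions
$$\begin{gathered}\lambda^\rho\le M\le\lambda^{1/(C_0N)},\qquad M^\rho\le R\le M^{1/C_0},\qquad(\log\log M)^{-5}\le\delta\le\delta_0,\\ \lambda'=\lambda M,\qquad \tfrac12MR\le M'\le2MR,\qquad RM^\rho\le R'\le M,\qquad\tfrac12\delta\le\delta'\le\delta.\end{gathered} \tag{5.1}$$
In particular $K_k\lesssim1$, and $e^{-c\delta^CL}$ is negligible.

**Proposition 5.2** (Refinement). *For all $N,\rho,K$ there is $M_*$ with the following property. Assume (5.1) and $M\ge M_*$, and let $(u,f)$ be admissible. Then there is a solution $(u',f')$ which satisfies Definition 5.1 for the primed parameters, except that each quantity in (A4) may have deteriorated by $C\delta$. Moreover*
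$$\|f'-f\|_{C^N}\le\lambda^{-1/2},\qquad\|u'-u\|_{C^k}\le(\lambda'R^2)^k\quad\text{for }1\le k\le K.$$

**Proposition 5.3** (Dissipation). *For all $N,\rho$ there are $K$ and $M_*$ with the following property. Assume (5.1) and $M\ge M_*$. Let $(u,f)$ be admissible, with $\|u\|_{C^k}\le(\lambda R^3)^k$ for $1\le k\le K$. Then there are $\nu\in(0,1/\lambda]$, $t^*\in[1-\tau,1]$ and a smooth solution $(u^*,f^*)$ of (1.1) on $[0,t^*]\times\mathbb T^3$, vanishing near $t=0$, such that*
$$|u^*|\le4,\qquad\|f^*-f\|_{C^N}\le2\lambda^{-1/2},\qquad\nu\int_0^{t^*}\!\!\int_{\mathbb T^3}|\nabla u^*|^2\ge c .$$
*The constant $c>0$ is absolute.*

All norms in these statements are space-time norms in the original variables.

### 5.2. Proof of Theorem A

Let $\epsilon^{(N)}=1/(4C_0N)$ and $\delta_q=q^{-2}$ for $q\ge q_0$, with $q_0$ large. We will choose a nonincreasing sequence $\epsilon_q\ge q^{-1/2}$ with values in $\{\epsilon^{(N)}\}$. Define
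$$R_{q+1}=R_q^{1+\epsilon_q},\qquad M_{q+1}=M_qR_q,\qquad\lambda_{q+1}=\lambda_qM_q .$$
We start with $R_{q_0}$ very large and with both ratios $\log R/\log M$ and $\log M/\log\lambda$ equal to $\epsilon^{(1)}$. Afterwards we round the $\lambda_q$ to integers and redefine $M_q=\lambda_{q+1}/\lambda_q$; the conditions (5.1) leave room for this.

Before rounding, both ratios are nonincreasing and at least $\epsilon_q$. They converge to $\epsilon$ if $\epsilon_q$ stays equal to $\epsilon$. Also $\log\log M_q\ge\frac12\sqrt q$. Thus (5.1) holds with $\rho=\epsilon_q^2/2$, for every $N$ with $M_q\le\lambda_q^{1/(C_0N)}$.

The first solution is a Fourier truncation of the shear $\Phi_{\delta_{q_0}}(\lambda_{q_0}x_2)e_3$, switched on smoothly during $[\frac14,\frac12]$. It is admissible with $b=0$, $A=\mu=1$ and $|I|=2$. We apply Proposition 5.2 repeatedly, at first with $N=1$. Since $\sum_{q\ge q_0}\delta_q$ is small, (A4) persists.

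Suppose that we are iterating with $N$ and $\epsilon^{(N)}$, and with the $K$ given by Proposition 5.3. After sufficiently many steps, $\|u_q\|_{C^k}\le(\lambda_qR_q^3)^k$ for $1\le k\le K$. At such a step $q(N)$, with $M_{q(N)}$ large, Proposition 5.3 gives $\nu_N$, $t_N^*$ and $(u^*_N,f_N^*)$.

We then continue the inviscid iteration until $q^{-1/2}\le\epsilon^{(N+1)}$ and $M_q$ exceeds all thresholds for $N$ and $N+1$ with the next value of $\rho$. We lower $\epsilon_q$ to $\epsilon^{(N+1)}$. After finitely many further steps, (5.1) holds for $N+1$, and we raise $N$.

In this way $f_q$ converges in $C^\infty$ to some $f$, and $\|f_N^*-f_{q(N)}\|_{C^N}\to0$. Translate $(u_N^*,f_N^*)$ forward in time by $1-t_N^*$, which tends to zero, and extend by zero. The resulting solutions satisfy Theorem A. ∎

## 6. Refinement of the layers: proof of Proposition 5.2

It suffices to show that the conclusion eventually holds along every sequence of admissible solutions with $M\to\infty$. We work in stage units, for $z\in I$. The operators $\nabla$, $\operatorname{div}$, $\Delta$ and $P$ are horizontal.

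### Step 1: The background

Let $(v^0,\theta^0,p^0)$ be the given solution and $D^0=\partial_t+v^0\cdot\nabla$. Then $v^0$ solves the two-dimensional Euler equations, and $D^0\theta^0=0$.

We define the classes in the Lagrangian coordinates of $v^0$ which equal $(x,y)$ at $t=1$. The variable $x$ has frequency $R^5/M$, and all other variables have frequency $R$.

By (A1) and (A2), the final vorticity is $O(\varepsilon)$. Transport of vorticity, Lemma 3.1 and a continuity argument give
$$\nabla v^0=O(\varepsilon),\quad\nabla^2p^0=O(\varepsilon^2),\quad\partial_xv_1^0=O(\varepsilon/M),\quad v^0=O(\lambda\tau),\quad\theta^0=O(1),\quad\partial_x\theta^0=O(R^3/M). \tag{6.1}$$
The third bound uses $D^0\nabla v^0=O(\varepsilon^2)$.

We write $F=O_{\rm div}(B)$ if $F=O(B)$ and $\bar F=\operatorname{div}\Xi$ with $\Xi=O(B)$. Integration along a divergence-free field $U$ as in Lemma 3.1(ii) preserves this form, because
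$$(\partial_t+U\cdot\nabla)\operatorname{div}\Xi=\operatorname{div}(\partial_t\Xi+U\cdot\nabla\Xi-\Xi\cdot\nabla U).$$
For $\Xi=O(1)$ independent of $s$, we have the gain
$$P\big((\operatorname{div}\Xi)\,e_2\big)=\nabla^\perp\Delta^{-1}\operatorname{div}\partial_x\Xi=O(h). \tag{6.2}$$

### Step 2: An approximate solution of the porous media equation

We fix the following cutoffs.

* A smooth $\chi:\mathbb R\to[0,1]$, equal to $0$ below $\frac14$ and to $1$ above $\frac38$.
* A function $\ell(t)$, equal to $L$ times a fixed smooth function, with $\ell=L$ for $t\le\frac14$ and $\ell=0$ for $t\ge\frac12$, strictly decreasing in between.
* Functions $\gamma,\chi_1\in C_c^\infty(I)$ varying on the scale $\delta$, with $\int\gamma=0$, $0\le\chi_1\le1$ and $\gamma=1$ on $\operatorname{supp}\chi_1$. We require $\chi_1=1$ on the $\delta$-neighborhood of an interval $I'$ of length $|I|-C\delta$.

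With $g=\gamma(z)\ell'(t)$, our first goal is to solve, for each $z$,
$$D\theta=0,\qquad D=\partial_t+\big(v^0+gP(\theta e_2)\big)\cdot\nabla. \tag{6.3}$$

We define a profile in label variables $(X,Y)$. For $Y=2\pi j+Y'$ with $Y'\in J_\delta$, let $A_j,\mu_j$ be the values of $A,\mu$ at $(X,2\pi j)$, and set
$$\theta^a=\theta_*(X,Y)+A_j\big[\Theta(\mathsf t,s,Y')-\Phi_\delta(Y')\big],\qquad\mathsf t=A_j\ell(t)+L\big(1-\chi(\mu_j)\chi_1(z)\big).$$
Elsewhere $\theta^a=\theta_*$. By Lemma 4.1, $\theta^a=O(1)$.

The fast part of $\theta^a$ is *localized*. By this we mean that it is negligible outside
$$\mathcal Z=\{\mu_j\ge\tfrac14,\ Y'\in J^1_\delta,\ z\in\operatorname{supp}\chi_1\},$$
and negligible for $t\le t_1$, for each fixed $t_1<\frac12$. All fast parts in this section will be localized. By (A2), (A3) and interpolation, on $\mathcal Z$ we have $\theta^a=b(X,2\pi j)+A_j\Theta+O(h)$.

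Next we choose the labels. Consider divergence-free fields, independent of $s$, of the form
$$U=v^0+gP(\theta^0e_2)+O(M^{-1/2}).$$
Let $(X,Y)$ be transported by $U$, and equal at $t=0$ to the Lagrangian coordinates of $v^0$. By (6.1), the normalized gradient of $U$ is $O(1/R)$. Lemma 3.1 shows that the classes are the same in the variables $(X,Y)$. Averaging (4.1) in $s$ gives
$$\partial_t\bar\theta^a+\operatorname{div}\Big(U\bar\theta^a+g\,\overline{(\tilde\theta^a)^2}\,\nabla^\perp X\Big)=0. \tag{6.4}$$
Hence $\bar\theta^a-\theta^0=O_{\rm div}(1)$.

A variation of $U$ of size $B$ moves the labels by a divergence-free field of size $\mathcal RB$. It therefore changes $\bar\theta^a$ by $O_{\rm div}(\mathcal RB)$. By (6.2), the map $U\mapsto v^0+gP(\bar\theta^ae_2)$ is a contraction. From now on $U$ is its fixed point, so that $\nabla U=O(h)$.

The phase is $s=M\phi$, where $\phi$ is transported by $U$ and $\phi=x$ at $t=1$. Thus $\nabla\phi=e_1+O(h)$. A dot denotes the time derivative at fixed $(s,X,Y)$, and brackets are taken in $(s,Y)$.

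For a fast field $F=O(1)$, and for a fast divergence-free field $\xi=O(1)$, Section 3.2 gives
$$PF=F_2e_2+O(h),\qquad\xi\cdot\nabla=\{\partial_s^{-1}\xi_2,\cdot\}+O(h). \tag{6.5}$$
Consequently, if $\xi=O(1)$ is divergence-free and $\bar\xi=O(h)$, then $\xi\cdot\nabla$ maps $O(1)$ to $O_{\rm div}(\mathcal R)$. By (6.2), this applies to $\xi=P(Fe_2)$ with $F=O_{\rm div}(1)$. So for every $\theta=\theta^a+O_{\rm div}(h)$, the operator in (6.3) satisfies
$$DF=\dot F+\dot{\mathsf t}\,\{\Psi,F\}+O(h)\qquad\text{for }F=O(1). \tag{6.6}$$
In particular $D\theta=O(h)$.

For $\theta=\theta^a$, equation (6.4) shows that the mean of $D\theta^a$ is
$$g\operatorname{div}\Big(\overline{\tilde\theta^aP(\tilde\theta^ae_2)}-\overline{(\tilde\theta^a)^2}\,\nabla^\perp X\Big).$$
Therefore
$$D\theta^a=O_{\rm div}(h). \tag{6.7}$$

### Step 3: The linearized equations

Let $\theta=\theta^a+O_{\rm div}(h)$, and write $P(\theta e_2)=\theta e_2-\nabla q$. Define
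$$\mathcal L\vartheta=D\vartheta+gP(\vartheta e_2)\cdot\nabla\theta,\qquad\mathcal J_\pm\xi=P\big[D\xi\pm g\,\nabla^2q\,\xi\big],$$
and
$$\mathcal G=\{\mu_j\ge\tfrac38,\ Y'\in J_\delta^0,\ \chi_1(z)=1,\ s\in J_{\delta'}\}.$$

**Lemma 6.1.** *There are linear solution operators with the following properties.*

(i) *For divergence-free $F=O(1)$, the equation $\mathcal J_\pm\xi=F$ has a divergence-free solution $\xi=O(\mathcal R)$. If $\bar F=O(h)$, then $\bar\xi=O(h)$. For $\mathcal J_+$, one may prescribe $\xi(1)=P(\eta_*e_2)$, for any fast $\eta_*=O(1)$ supported in $\mathcal Z$. For $\mathcal J_-$, the solution vanishes as long as $F$ has vanished, and $\tilde\xi=O(h)$ if $\tilde F=O(h)$.*

(ii) *Let $F=O_{\rm div}(1)$ vanish for $t\le\frac18$. Then $\mathcal L\vartheta=F$ has a solution $\vartheta=O_{\rm div}(\mathcal R)$ which vanishes for $t\le\frac18$ and satisfies $|\vartheta(1)|\lesssim h$ on $\mathcal G$.*

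*Proof.* (i) From $\Delta q=\partial_y\theta$ we get
$$\nabla^2q=\bar\theta_y\,e_2\otimes e_2+\partial_x^2\tilde q\;e_1\otimes e_1+O(h),\qquad\partial_x^2\tilde q=O(\mathcal R).$$
We show that the mean and fast parts decouple up to $O(h)$.

Let $\xi=O(1)$ be divergence-free and independent of $s$. Then $\nabla\xi_2=O(h)$. Up to $O(h)$, the fast terms inside the bracket of $\mathcal J_\pm\xi$ are parallel to $e_1$, so (6.5) removes them. The term $\bar\theta_y\xi_2e_2=\operatorname{div}(\bar\theta\xi)e_2+O(h)$ is removed by (6.2). Hence $\mathcal J_\pm\xi=P\dot\xi+O(h)$.

For the mean part we integrate $\dot\xi'=\bar F$ and take $\xi=P\xi'$. We integrate from $t=1$ for $\mathcal J_+$ and from $t=0$ for $\mathcal J_-$. The error is $O(h)$, because
$$P(\partial_t+U\cdot\nabla)\nabla\varpi=-P\big[(\nabla U)^T\nabla\varpi\big].$$

Now let $\xi=P(\eta e_2)$, with $\eta=O(1)$ fast and localized. The mean of $\{\Psi,\eta\}$ is a $Y$-derivative, so (6.2) removes it. By (6.5) and (6.6),
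$$\mathcal J_\pm\xi=\Big(\dot\eta+\dot{\mathsf t}\,\{\Psi,\eta\}^\sim\pm\dot{\mathsf t}\,\bar\Theta_y\eta\Big)e_2+O(h).$$
Since $\dot{\mathsf t}\le0$, Lemma 4.1(iii) and Duhamel's formula invert the operator in parentheses with norm $\mathcal R$. We solve backward in $t$ for the sign $+$ and forward for the sign $-$.

A derivative of the evolution operator with respect to one of its two times costs one derivative in $(s,Y)$. The assigned frequencies of $t,X,z$ are therefore preserved. Localization in $\mathcal Z$ is clear. Localization in time follows from the exponential decay, since $\mathsf t$ changes by at least a fixed multiple of $L$ between two fixed times in $(\frac14,\frac12)$.

We have constructed an approximate inverse which does not mix mean and fast parts and has error $O(h)$. A Neumann series proves (i).

(ii) By (6.6) and the flow bounds in Lemma 4.1(iii), we can solve $D\vartheta_1=F$ forward in time. Taking the mean of the equation shows that $\vartheta_1=O_{\rm div}(\mathcal R)$.

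Choose a fast $\psi_*=O(\mathcal R)$, supported in $\mathcal Z$, such that
$$\{\psi_*,A_j\Theta(0)\}=\vartheta_1(1)\quad\text{on }\mathcal G.$$
To do so, integrate in $s$ along the level curves of $\Theta(0)$, which are graphs over $s$. Then cut off outside $\mathcal G$, and restore the zero mean by a bump supported in $s\notin J_{\delta'}$.

Solve $\mathcal J_+\xi=gP(\vartheta_1e_2)$ with $\eta_*=\partial_s\psi_*$. By (6.2) and (i), $\bar\xi=O(h)$.

Let $V$ be the velocity in (6.3). The field $D\xi-\xi\cdot\nabla V$ is divergence-free, so it equals its projection. This gives the identity
$$\mathcal L(\xi\cdot\nabla\theta)=\big[\mathcal J_+\xi-P(\xi\cdot\nabla v^0)\big]\cdot\nabla\theta+\xi\cdot\nabla D\theta .$$
Put $\vartheta=\vartheta_1-\chi(2t)\,\xi\cdot\nabla\theta$. For $t\le\frac14$ we have $g=0$ and the fast parts vanish, so $\xi\cdot\nabla\theta=O_{\rm div}(h)$ there. Hence $\mathcal L\vartheta=F+O_{\rm div}(h)$. By (6.5), $|\vartheta(1)|\lesssim h$ on $\mathcal G$. Another Neumann series concludes the proof. ∎

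Equation (6.3) for $\theta^a+\vartheta$ reads
$$\mathcal L\vartheta=-D\theta^a-gP(\vartheta e_2)\cdot\nabla\vartheta,$$
where $\mathcal L$ and $D$ are taken at $\theta^a$. By (6.7), Lemma 6.1 and the contraction principle, (6.3) has a solution $\theta_0$ with
$$\theta_0=\theta^a+O_{\rm div}(h),\qquad|\theta_0(1)-\theta^a(1)|\lesssim h^2\ \text{ on }\mathcal G. \tag{6.8}$$
From now on $D,q,\mathcal L,\mathcal J_\pm$ refer to $\theta_0$.

### Step 4: The Euler equations in a vibrating frame

With the fast time $\omega=t/\tau$, let
$$G=g\,(\sqrt2\cos\omega,1),\qquad\tau\partial_z\mathbf d=-\tfrac12G.$$
Since $\int\gamma=0$, the displacement $\mathbf d(t,z)$ can be taken with support in $I$. Set
$$\mathbf D=\partial_t+v\cdot\nabla+\tau\theta\partial_z,\qquad\partial_*=\tau\partial_z+\tfrac12G\cdot\nabla.$$
Suppose that
$$\mathbf Dv+\nabla p=\theta\,\partial_tG+\tfrac12(\tau\theta^2\partial_zG+SG),\qquad\mathbf D\theta=S,\qquad\operatorname{div}v+\tau\partial_z\theta=0. \tag{6.9}$$
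A direct computation shows that $(v+\mathbf D\mathbf d,\theta)$, evaluated at $(x,y)-\mathbf d$, then solves the Euler equations in stage units, with force
$$\big(\partial_t^2\mathbf d,\ S+\iota^2\partial_*p\big). \tag{6.10}$$

Let $p_<$ be a smooth Fourier truncation of $\bar p$ at horizontal frequency $\varepsilon^{-10}/\lambda$. We take
$$S=c_*-\iota^2\partial_*(p-p_<),$$
where $c_*(t,z,\omega)$ will keep the horizontal mean of $\theta$ constant. We look for
$$v=v^0+w,\qquad w=\theta G-\nabla Q+m,\qquad\Delta Q=G\cdot\nabla\theta+\tau\partial_z\theta,\qquad\operatorname{div}m=0 .$$
The third equation in (6.9) then holds. Modulo gradients,
$$\mathbf D\nabla Q=-(\nabla v^0)^T\nabla Q+\nabla^2Q\,m+\theta\nabla(G\cdot\nabla Q)+\tau\theta\partial_z\nabla Q.$$
So the first two equations in (6.9) become
$$P\Big[\mathbf Dm-\nabla^2Q\,m-\theta\nabla(G\cdot\nabla Q)+w\cdot\nabla v^0+(\nabla v^0)^T\nabla Q-\tau\theta\partial_z\nabla Q+\tfrac12(\tau\theta^2\partial_zG+SG)\Big]=0 \tag{6.11}$$
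and the case $k=1$ of
$$D^0\theta^k+\operatorname{div}(w\theta^k)+\tau\partial_z\theta^{k+1}=k\theta^{k-1}S. \tag{6.12}$$
The other cases of (6.12), where $k$ is an exponent, follow from this one. The pressure, normalized to have zero horizontal mean, is recovered from the gradient part of (6.9).

### Step 5: Solution by a power series

We treat $\omega$ as an independent variable, so that $\partial_t$ becomes $\partial_t+\varepsilon^{-2}\partial_\omega$. The mean in $\omega$ is denoted by $\langle\cdot\rangle$. We expand in powers of $\varepsilon$, with $\tau=\varepsilon^2$ and with $\varepsilon^{-1}\nabla v^0$ regarded as a coefficient:
$$\theta=\theta_0+\sum_{n\ge1}\varepsilon^n\theta_n,\qquad m=\sum_{n\ge1}\varepsilon^nm_n .$$
The coefficients $\theta_0,\theta_1,m_1$ do not depend on $\omega$.

The quantity $\varepsilon^2\nabla(p-p^0)$ is a power series, whose $n$-th coefficient involves unknowns of order at most $n$. Moreover $p-p_<=\lambda\varepsilon^{10}\mathcal T\nabla p$, where $\mathcal T$ has norm $1$. The background pressure enters $S$ only through $\mathcal T\nabla^2p^0$. Therefore $S-c_*$ is $\lambda^{-1}\varepsilon^4$ times a power series, and its $n$-th coefficient involves only unknowns of order at most $n-4$.

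The operator $\nabla\Delta^{-1}$ has norm $\lambda$, which we cannot afford to lose. We avoid this loss by using all the conservation laws (6.12). Say that $F$ has *size* $B$ if
$$F=O_{\rm div}(B)+O(B/\lambda).$$
If in addition $F$ has zero horizontal mean, then $F=O_{\rm div}(B)$.

We claim that there is an absolute constant $C_2$, independent of $C_1$, for which the following holds with $B_n=M^{C_2(2n-1)}$. The equations can be solved order by order, with coefficients vanishing for $t\le\frac18$, and for $n\ge1$
$$\theta_n=O_{\rm div}(B_n),\qquad m_n=O(B_n),\qquad S_n=O(B_n/\lambda),\qquad(\theta^k)_n\text{ has size }B_n\text{ for every }k. \tag{6.13}$$

*Order zero.* We have $\langle G\rangle=ge_2$ and $\langle G\otimes G\rangle=g^2\,\mathrm{Id}$. The average of (6.12) is therefore (6.3). The average of (6.11) is $g^2P(\theta_0\nabla\theta_0)=0$. The nonconstant modes in $\omega$ determine $\theta_2-\langle\theta_2\rangle$ and $m_2-\langle m_2\rangle$. By (6.3), $\theta_0^k-(\theta^0)^k$ has size $\mathcal R$ for every $k$.

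*Order $n\ge1$.* The lower orders and the oscillating parts of order $n$ are known. We choose the $n$-th coefficient of $c_*$ so that $S_n-\partial_z(\theta^2)_{n-2}$ has zero horizontal mean.

In the average of (6.11), the unknown $\langle\theta_n\rangle$ occurs only in the term $g^2P\nabla(\theta_0\langle\theta_n\rangle)$, which vanishes. The averaged equations are thus
$$\mathcal J_-\langle m_n\rangle=F_n,\qquad\mathcal L\langle\theta_n\rangle=H_n-\operatorname{div}(\theta_0\langle m_n\rangle),$$
with known $F_n$ and $H_n$. By the induction hypothesis and the choice of $c_*$, the term $H_n$ has divergence form. We solve both equations by Lemma 6.1. The nonconstant modes in $\omega$ give the oscillating parts of order $n+2$.

Now (6.12) holds through order $n$ for every $k$. Its average at order $n$, integrated along $v^0$, bounds the size of $\langle(\theta^k)_n\rangle$. Its order $n-2$ bounds the size of the oscillating part of $(\theta^k)_n$.

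Each quantity in (6.13) is thus obtained by a bounded number of operations, each of norm $M^C$, from products of earlier coefficients of total order at most $n$. Such a product is $O(M^{C_2(2n-2)})$, since powers of $\theta_0$ are $O(1)$. This proves (6.13) for large $C_2$.

If $C_1\ge4C_2+10$, the series converge and solve (6.9). Moreover
$$\theta=\theta_0+O(M^{-3}),\qquad m=\varepsilon m_1+O(\varepsilon M^{-3}). \tag{6.14}$$

We need a sharper bound on $m_1$. It solves
$$\mathcal J_-m_1=-\varepsilon^{-1}gP\big[P(\theta_0e_2)\cdot\nabla v^0+(\nabla v^0)^T\nabla q\big].$$
The right-hand side is $O(\mathcal R)$. We have $P(\tilde\theta_0e_2)=\tilde\theta_0e_2+O(h)$, $\nabla\tilde q=O(h)$ and $\partial_yv_2^0=O(\varepsilon/M)$. By (6.5), the fast part of the right-hand side is therefore $O(h)$. Lemma 6.1 gives $m_1=O(\mathcal R)$ and $\tilde m_1=O(h)$. Hence
$$\nabla m_1=O(\mathcal R),\qquad\partial_y(m_1)_2=O(h). \tag{6.15}$$

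### Step 6: The new admissible solution

All the operations above are local in $z$ and commute with translations in $z$. So the solution equals the background outside $\operatorname{supp}\gamma$, and it is independent of $z$ near $I'$. For $t\ge\frac12$ it does not depend on $\omega$. For such $t$, and $z$ near $I'$, the force (6.10) vanishes and $v=v^0+m$.

Let $\chi_\delta$ be a cutoff supported in $J^0_\delta$ and equal to $1$ on an interval of length $2\pi-C\delta$. At $t=1$ and for $z\in I'$, define
$$\mu'=\chi(\mu_j/2)\,\chi_\delta(Y'),\qquad b'=b+\chi(4\mu')(\bar\theta^a-b),\qquad A'=A+\chi(4\mu')\big(A_j\mathsf a_0(Y')-A\big).$$
Wherever $\mu'\ge\frac3{32}$, equations (6.8) and (6.14) give
$$\theta=b'+A'\Phi_{\delta'}(s)+O(h), \tag{6.16}$$
and the error is $\lesssim h^2$ for $s\in J_{\delta'}$. Recall that $s=Mx$ at this time.

The new stage units are $(x',y')=(My,Mx)$. In them, the final values and $b',A',\mu'$ have frequency $R/M$ in $x'$ and $R$ in $y'$. Both are below the thresholds in (A1) by a power of $M$. A smooth Fourier truncation therefore enforces (A1) with a negligible change. Property (A3) follows from (6.16), and the bounds on $b',A',\mu'$ in (A2) are clear.

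In the new units, velocity gradients are multiplied by $\tau'/\tau\lesssim R^{-2C_1}$, while $\varepsilon'$ is comparable to $\varepsilon R^{-C_1}$. So (6.1), (6.14) and (6.15) give the rest of (A2), provided $C_1$ is large.

The label map preserves area. Each period in $Y$ which meets $\{\mu\ge\frac78\}$ has $\mu_j\ge\frac34$. With Lemma 4.1(ii), this shows that the quantities in (A4) deteriorate by at most $C\delta$.

It remains to make the solution exact. Adjust the truncated datum by a negligible constant, so that $\theta$ has exactly the old horizontal mean. Solve the unforced, $z$-independent Euler equations backward from this datum. On $[\frac12,1]$ the result differs from our solution near $I'$ by a negligible amount. Indeed, the horizontal velocity gradients are bounded by $1$, which gives stability in $L^2$, and all higher norms are polynomially bounded.

We glue in this exact solution for $t\ge\frac34$ and $z\in I'$. We glue in the old solution for $t\le\frac1{10}$ and near $\partial I$. Then we make the horizontal mean of $\theta$ exactly constant, and remove the remaining divergence by a horizontal gradient. These corrections are negligible, and they vanish where the solution is already exact.

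Finally we estimate the force. By construction, (6.10) equals
$$\big(\partial_t^2\mathbf d,\ c_*+\iota^2\partial_*p_<\big).$$
In the original variables this is bounded by $\lambda^{-1}\varepsilon^{-C}$, and each derivative costs at most $\varepsilon^{-C}$. For time derivatives of $p_<$, this follows by iterating $\partial_tF=D^0F-\operatorname{div}(v^0F)$ under the Fourier truncation. By (5.1), $\|f'-f\|_{C^N}\le\lambda^{-1/2}$ if $C_0$ is large. Each derivative of $u'-u$ in the original variables costs $\lesssim\lambda MR$, which gives the last estimate. ∎

## 7. Dissipation of the last layer: proof of Proposition 5.3

It suffices to work along a sequence with $M\to\infty$ on which the bound $\|u\|_{C^k}\le(\lambda R^3)^k$ eventually holds for each fixed $k$. We first carry out the construction of Section 6, and then perturb $u'$ just before the final time. All operators are now three-dimensional, and the notation of Section 6 is reset.

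### Step 1: Setting

We measure all lengths and times in units of $1/\lambda'$, and use the new axes $\mathbf x=(x,y,z)$. The origin of time lies $M^{1/4}$ units before the final time. We drop the primes from $b',A',\mu'$ and write $\Phi=\Phi_{\delta'}$. Let
$$a=M^{-1/200},\qquad k=a^{20},\qquad\sigma=a^{16},\qquad\beta=a^{12},\qquad\Lambda=\lambda^{N+4},\qquad\nu=2^{-3/2}\sigma\Lambda^{-2}.$$
Thus $\sigma^2=k\beta$. We adjust $a$ and $L$ by factors $1+o(1)$, so that the phases below are well defined on the torus.

We use profiles in the variables $(t,\mathbf x,\zeta,s)$, where $\zeta=kz$. The variables $s,\zeta$ have frequency $R$, and $\mathbf x$ has frequency $a^{100}$. Time has frequency $kR$ in Step 2 and $\sigma R$ afterwards. We write $\nabla'=\nabla_{\mathbf x}+ke_3\partial_\zeta$.

For $|t|\le M^{1/4}$, the solution $u'$ is a profile $u^0=O(1)$ which does not depend on $\zeta$. Its derivatives in $(t,\mathbf x)$ are $O(h)$. Outside $I$ this follows from the hypothesis on $u$, and there is no fast part there.

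Where the fast part is present, the phase is transported by $\bar u^0$ up to $O(\iota)$. After a correspondingly small shift in $s$, we may assume that it is a phase $\phi^0$ transported exactly by $\bar u^0$. Then
$$\nabla\phi^0=e_2+O(a^{100}),\qquad\tilde u^0_1,\tilde u^0_2=O(a^{100}).$$
By (6.16),
$$u_3^0=\theta^0+O(a^{100}),\qquad\theta^0:=b+A\Phi(s),\qquad\text{on }\mathcal U=\{\mu\ge\tfrac14,\ z\in I'\}. \tag{7.1}$$

Our unknown is $Z=(\bar u,w,\psi)$, where $w$ is fast and $\bar u,\psi$ do not depend on $s$. It represents the field
$$u=\bar u+\tilde u,\qquad \tilde u=Pw,\qquad\text{with phase }\phi=\phi^0+\psi/k.$$
With $\bar D=\partial_t+\bar u\cdot\nabla'$, consider the system
$$\begin{aligned}&\bar D\phi=0,\\&\partial_t\bar u+P\big[\bar u\cdot\nabla'\bar u+\operatorname{div}'\overline{\tilde u\otimes\tilde u}\big]=P(f^0+\bar F),\\&\bar Dw+(\nabla\bar u)^T(w-\tilde u)+P\big[\tilde u\cdot\nabla u-F\big]^\sim=0.\end{aligned} \tag{7.2}$$
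Here $f^0$ is the force of $u^0$, which has no fast part. Thus $Z^0=(\bar u^0,\tilde u^0,0)$ solves (7.2) with $F=0$.

The operator $\bar D+(\nabla\bar u)^T$ maps gradients to gradients. Hence (7.2) implies the Euler equations for $u$ with force $f^0+F$. In fixed point arguments, we replace $\bar u$ by $P\bar u$ in all terms other than $\partial_t\bar u$.

By (3.1), the system (7.2) has the form
$$\partial_tZ=k\,\mathcal N(Z)+\text{forces},$$
where $\mathcal N$ has Lipschitz constant $\mathcal R$. Setting $E_3=e_3-\psi_\zeta e_2$, we record that
$$\nabla'\phi=e_2+\psi_\zeta e_3+O(a^{70}),\qquad\tilde u=\tilde u_1e_1+\tilde u_3E_3+O(k\mathcal R)\,e_2,\qquad\partial_\zeta\bar u_3=O(a^{70}). \tag{7.3}$$
On profiles which are independent of $s$ and have zero mean in $\zeta$, we have $P=\operatorname{diag}(1,1,0)+O(a^{70})$. Only the parts independent of both $s$ and $\zeta$ are subject to nonlocal operators. So all dependence on $\zeta$ will remain supported in $\mathcal U$.

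### Step 2: A long wave curves the layer

Take $F=0$, use the time $\hat t=kt$, and write $Z=Z^0+Z'$. By (7.1) and (7.3), for small $Z'$ the system becomes
$$\partial_{\hat t}Z'=\mathcal AZ'+O\big(\mathcal R(k|Z'|+|Z'|^2)\big),$$
with the corresponding bound for differences. Here $|Z'|$ denotes a bound for $Z'$ in the sense of Section 3.1. In terms of the perturbations, with $u_1=\bar u_1+w_1$, the linear system is
$$\begin{gathered}(\partial_{\hat t}+b\partial_\zeta)\psi=-\bar u_2,\qquad(\partial_{\hat t}+b\partial_\zeta)\bar u_2=\tfrac12A^2\psi_{\zeta\zeta},\\(\partial_{\hat t}+\theta^0\partial_\zeta)u_1=0,\qquad(\partial_{\hat t}+b\partial_\zeta)w_2=0,\qquad\partial_{\hat t}\bar u_3=0,\\\partial_{\hat t}w_3+\big(\theta^0\partial_\zeta w_3-\theta^0_s\,\partial_s^{-1}\partial_\zeta w_3\big)^\sim=0 .\end{gathered}$$
The second equation uses $\overline{\tilde u_2\tilde u_3}=-\frac12A^2\psi_\zeta$ at linear order.

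We invert this system on modes $e^{\mathsf z\hat t+ij\zeta}$ with $\frac18\le\operatorname{Re}\mathsf z\le\frac38$. The first line has eigenvalues $-ijb\pm Aj/\sqrt2$, which avoid this strip. The equations in the second line are solved by division, and so is the last one when $j=0$.

For $j\ne0$, put $\mathsf z=-ij\mathsf c$ and $w_3=\partial_s\Xi$. The last equation, with a source $H$, becomes
$$ij\,(\theta^0-\mathsf c)^2\,\partial_s\frac{\Xi}{\theta^0-\mathsf c}=H+\varpi,$$
where $\varpi$ is a constant. Since $\Phi$ is distributed like the cosine,
$$\Big|\overline{(\theta^0-\mathsf c)^{-2}}\Big|=\frac{|\mathsf c-b|}{|(\mathsf c-b)^2-A^2|^{3/2}}\ne0 .$$
So periodicity determines $\varpi$. The condition $\bar\Xi=0$ determines the constant of integration, because $\mathsf c\neq b$.

Since $|\operatorname{Im}\mathsf c|\ge1/(8|j|)$, the inverse is polynomially bounded in $(\mathsf z,j)$. Each derivative in $s$, $b$ or $A$ costs one more power of $j$. By Fourier–Laplace inversion, $\partial_{\hat t}-\mathcal A$ has an inverse of norm $\mathcal R$ on functions of the form $e^{\hat t/4}O(1)$.

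Let $\chi_2(z)$ be a cutoff supported in $I'$ and equal to $1$ on its middle half. The linear system has the solution
$$(\psi,\bar u_2)=\beta\,\chi(\mu)\chi_2(z)\,e^{A\hat t/\sqrt2}\sin(\zeta-b\hat t)\,(-\sqrt2,\ A), \tag{7.4}$$
with all other components zero. Cut off the remainder terms outside $[-L,1]$ and apply the contraction principle. We obtain a solution $Z^1$ of (7.2) for $-L\le\hat t\le1$, such that $Z^1-Z^0$ equals (7.4) up to $O(\mathcal R\beta^2)$. For $\hat t\le-L/2$ the difference $Z^1-Z^0$ is negligible, and we cut it off there.

### Step 3: Viscous pulses

Let $T=8L\lfloor a^{-2}\rfloor/\sigma$, so that $kT\lesssim a^2$. Divide $[0,T]$ into consecutive pairs of windows, each window of length $4L/\sigma$.

Let $s_0\in J_{\delta'}$ be the zero of $\Phi$. Define
$$\chi_*=c_1\,\chi_3(s-s_0)\,\chi_3(\zeta)\,\chi(\mu/2)\,\chi_4(z).$$
Here $\chi_3$ is a fixed narrow bump at the origin. The cutoff $\chi_4$ is supported in $\{\chi_2=1\}$ and equals $1$ on the middle quarter of $I'$. The constant $c_1$ is small.

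On $[0,T]$ we measure $Z-Z^1$ in a weighted sense: we divide the components of $\bar u$ by $(\sigma,\beta,1)$, those of $w$ by $(\sigma,1,1)$, and $\psi$ by $\beta$. We consider the ball
$$Z=Z^1+\Big(0,\ \frac tT\,\partial_s(\chi_*^2)\,e_3,\ 0\Big)+O(a^{1/2}). \tag{7.5}$$
For $Z$ in this ball, set
$$\theta=u_3,\qquad \mathsf g=2\beta^{-1}\big(\partial_\zeta\bar u_2-\tilde\theta\,\psi_{\zeta\zeta}\big),\qquad D=\partial_t+u\cdot\nabla.$$
On the support of $\chi_*$, up to $O(a^{1/2}\mathcal R)$, we have
$$\theta=\theta^0+\frac tT\partial_s(\chi_*^2),\qquad\mathsf g=2\big(A\cos\zeta-\sqrt2\,\tilde\theta\sin\zeta\big),\qquad\sigma^{-1}\partial_su_1=0. \tag{7.6}$$
By Lemma 4.1(i), if $c_0,\delta_0$, the support of $\chi_3$ and then $c_1$ are small, $\theta_s$ and $\mathsf g$ are within one percent of $\frac12$ and $2$ there.

Consider a window starting at time $t_j$. Give it the sign $+$ or $-$ according to its position in the pair, and use the time $r=\sigma(t-t_j)\in[0,4L]$. Solve
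$$D\varphi=0,\qquad\varphi(t_j)=\pm x-\sigma z/L .$$
Since $D=\partial_t+O(k\mathcal R)$ on profiles, a Neumann series gives
$$\kappa:=\partial_s\varphi=\int_0^r\big(\theta_s/L\mp\sigma^{-1}\partial_su_1\big)\,dr'+O(a^4\mathcal R).$$

Add the variable $\vartheta=\Lambda\varphi$, with frequency $1$, and denote the mean in $\vartheta$ by $\langle\cdot\rangle$. A *pulse* is a divergence-free field $W$ with $\langle W\rangle=0$ and
$$P\big[DW+W\cdot\nabla u+W\cdot\nabla W-\langle W\cdot\nabla W\rangle\big]=\nu\Delta W. \tag{7.7}$$
We use the components defined by
$$W=\sigma W^1e_1+\sigma W^2e_2+W^3E_3.$$

By (7.3), on profiles independent of $\vartheta$ the operator $W\cdot\nabla$ is $\sigma W^2\partial_s+kW^3\partial_\zeta$, up to much smaller terms. Using also the first equation of (7.2), we find that each of $DE_3$ and $E_3\cdot\nabla u$ equals $\frac12\sigma^2\mathsf g\,e_2$, up to terms whose components are $O(k\mathcal R)$.

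The pairing of $\nabla\varphi/\sigma$ with $W$ is $\pm W^1+\kappa W^2-W^3/L$. The vector $\sigma\nabla\varphi$ has components $(\pm1,\kappa,0)$. Both statements hold with coefficients accurate to $O(a^4\mathcal R)$. Hence the principal part of (7.7) is
$$\begin{gathered}\partial_rW+\big(\sigma^{-1}\partial_su_1\,W^2,\ \mathsf gW^3,\ \theta_sW^2\big)+\varpi\,(\pm1,\kappa,0)=2^{-3/2}(1+\kappa^2)\,\partial_\vartheta^2W,\\ \pm W^1+\kappa W^2-W^3/L=0,\end{gathered} \tag{7.8}$$
where $\varpi$ enforces the constraint.

The remainder consists of a linear operator of norm $a^4\mathcal R$ and a quadratic operator of norm $\mathcal R$. The second bound follows from (3.1), applied in $\vartheta$. Their Lipschitz constants with respect to $Z$ obey the same bounds. We eliminate $W^1$ by the divergence condition, and regard (7.7) and (7.8) as equations for $(W^2,W^3)$.

First freeze the coefficients of (7.8) at the values (7.6), taken at the beginning of the pair, with $\kappa=\theta_sr/L$. On the harmonic $e^{il\vartheta}$ we obtain the matrix
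$$\begin{pmatrix}0&-\mathsf g/(1+\kappa^2)\\-\theta_s&0\end{pmatrix}-2^{-3/2}l^2(1+\kappa^2)\,\mathrm{Id},$$
up to an error bounded by $C/L$. Diagonalization produces another error of this size. The eigenvalues are
$$\pm\Big(\frac{\mathsf g\theta_s}{1+\kappa^2}\Big)^{1/2}-2^{-3/2}l^2(1+\kappa^2).$$
All are at most $-c$, except for the larger one when $|l|=1$. That eigenvalue decreases through zero, transversally in $\kappa$, at a time $r_*$ close to $2L$.

We integrate this exceptional component starting from $r_*$, and all others starting from $0$. For a small fixed $c$, the resulting operator has norm at most $C\sqrt L$ on functions bounded by $e^{-c(r-r_*)^2/L}$. This absorbs the errors of size $C/L$. Differentiating the equation in the parameters costs only powers of $L$ and factors $K_k$.

From now on, all bounds on pulses include this Gaussian weight. In particular, pulses are negligible near the ends of their windows, and we cut them off there.

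The same argument gives a homogeneous solution $\hat W\cos\vartheta$, whose exceptional component equals $1$ at $r_*$. It is a bump of width $\sqrt L$ along the growing eigenvector, up to a weighted error $CL^{-1/2}$. The four quantities
$$-\int\hat W^2\hat W^3\,dr,\qquad\mp\int\hat W^2\hat W^1\,dr,\qquad\int(\hat W^2)^2\,dr,\qquad\int(\hat W^3)^2\,dr \tag{7.9}$$
are therefore positive and comparable to $\sqrt L$. By reflection, they are the same for the two windows of a pair.

A Neumann series now gives an inverse and a homogeneous solution for (7.8) with its true coefficients. The quantities (7.9) change by $O(a^{1/2}\mathcal R)$. Hence, for each pair, there are unique amplitudes $\alpha_\pm\ge0$ with
$$\frac12\sum_\pm\alpha_\pm^2\int\hat W_\pm^2\hat W_\pm^3\,dr=-a^2\chi_*^2,\qquad\sum_\pm\alpha_\pm^2\int\hat W_\pm^2\hat W_\pm^1\,dr=0. \tag{7.10}$$
Each $\alpha_\pm$ is $a\chi_*$ times a smooth positive function.

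Finally, the contraction principle gives solutions of (7.7), supported in $\operatorname{supp}\chi_*$, with components
$$W_\pm=\alpha_\pm\hat W_\pm\cos\vartheta+O(a^2\mathcal R). \tag{7.11}$$
With respect to $Z$, the main term has Lipschitz constant $a\mathcal R$, and the remainder has Lipschitz constant $a^2\mathcal R$.

### Step 4: The mean flow

We solve (7.2) on $[0,T]$ with $Z(0)=Z^1(0)$ and
$$F=-\operatorname{div}\langle W\otimes W\rangle,$$
where $W$ is the sum of the pulses associated with $Z$.

The map $\mathcal N$ has Lipschitz constant $\mathcal R$ in the weighted sense as well. Indeed, apart from terms of size $a^{70}$, every term in the equations for $\bar u_1$ and $w_1$ contains a factor $\bar u_1-\bar u_1^0$ or $w_1$. Every term in the equations for $\bar u_2$ and $\psi$ contains a factor $\bar u_2-\bar u_2^0$, $\psi_\zeta$ or $\tilde u_2$, and the last is controlled by (7.3). After integration in time, $k\mathcal N$ therefore contributes a Lipschitz constant $kT\mathcal R\lesssim a^2\mathcal R$.

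In the weighted sense, the force enters the equation for $w$ as
$$-\sigma\,\partial_s\big(\sigma\langle W^2W^1\rangle e_1+\langle W^2W^3\rangle e_3\big).$$
All its other contributions to (7.2) are $O(\sigma a^6\mathcal R)$.

By (7.10) and (7.11), each completed pair of windows adds
$$a^2\partial_s(\chi_*^2)\,e_3+O(a^3\mathcal R)$$
to $w$. The main term here does not depend on $Z$; this is the reason for imposing (7.10) with the true coefficients. There are at most $a^{-2}$ pairs, and an incomplete pair contributes $O(a^2\mathcal R)$.

The integral form of (7.2) thus maps the ball (7.5) into itself, with Lipschitz constant $a\mathcal R$. Let $Z$ be its fixed point.

### Step 5: Conclusion

Evaluate $u+W$ at the phases, and remove its negligible divergence. Extend it by $u'$ to earlier times. Call the result $u^*$, and let $t^*$ be the time corresponding to $T$. By (7.2) and (7.7), $u^*$ solves the Navier–Stokes equations with force
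$$f^0-\nu\Delta u+\text{a negligible term},$$
where $u=u'$ at the earlier times.

In the original variables the viscosity is $\nu/\lambda'\le\lambda^{-2N-8}$, and each derivative of $u$ costs at most $\lambda^2$. Hence $\|f^*-f'\|_{C^N}\le\lambda^{-1/2}$. The bound $|u^*|\le4$ is clear.

The total dissipation is unchanged by our rescaling. Its leading part comes from the derivative of $W$ in $\vartheta$. By Section 3.2, we may average in $\vartheta$, $s$ and $\zeta$. Using $|W|\ge|W^3|$ and (7.11), we obtain
$$\nu\int_0^T\!\!\int|\nabla u^*|^2\ \ge\ c\sum_{\text{windows}}\iiint\alpha_\pm^2\Big(\int(\hat W^3_\pm)^2\,dr\Big)\,ds\,d\zeta\,d\mathbf x-o(1).$$
By (7.9) and (7.10), each pair contributes at least $c\,a^2\iiint\chi_*^2$. There are $\lfloor a^{-2}\rfloor$ pairs. Finally, $\iiint\chi_*^2\ge c$, because $|\{\mu\ge\frac78\}|\ge\frac14$ and $|I'|\ge\frac12$. This proves Proposition 5.3 and completes the proof of Theorem A. ∎
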